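\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage{enumerate}
\usepackage[left=3.5cm, right=3.5cm]{geometry}
\numberwithin{equation}{section}

\title{Common subgraphs of graphs with uncountable chromatic number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{tclaim}{Claim}[prop]
\newtheorem{obs}[prop]{Observation}
\newtheorem{prob}[prop]{Problem}
\newtheorem{quest}[prop]{Question}

\DeclareMathOperator{\stem}{stem}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\lh}{lh}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\uhr}{\upharpoonright}
\newcommand{\cat}{{}^\frown}
\newcommand{\setm}{\setminus}

\begin{document}

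\begin{abstract}
An old problem of P. Erd\H os asks whether any two graphs of chromatic number $\aleph_1$ have a common subgraph of chromatic number $4$, or even one of chromatic number $\aleph_0$. We answer the second question negatively in ZFC: there are two graphs of chromatic number $\aleph_1$ and size at most continuum such that every graph which embeds into both is $42$-colourable. The same holds with any infinite successor cardinal $\kappa^+$ in place of $\aleph_1$, for graphs of size at most $2^\kappa$. The question about $4$-chromatic subgraphs remains open.
\end{abstract}

\maketitle

\section{Introduction}

The chromatic number $\chi(G)$ of a graph $G$ is the least number of colours in a vertex colouring without monochromatic edges. Two graphs of chromatic number $\aleph_0$ can have very little in common. Indeed, by a theorem of P. Erd\H os \cite{prob}, there are finite graphs $F_n$ with $\chi(F_n)\geq n$ whose girth exceeds the size of all the earlier ones. The disjoint union of the $F_{2n}$ and that of the $F_{2n+1}$ share only forests.

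Uncountably chromatic graphs resemble each other much more. Erd\H os and A. Hajnal \cite{EH0} proved that each of them contains all finite bipartite graphs. Erd\H os, Hajnal and S. Shelah \cite{EHS}, and independently C. Thomassen \cite{thomassen}, proved that each of them contains all sufficiently long odd cycles. So any two have a common $3$-chromatic subgraph, although no fixed $3$-chromatic graph appears in all of them. This led to the following problem (see \cite{EH85, Er87} and \cite[Problem 62]{bloom}; part (a) is also discussed in the survey \cite{reiher}).

\begin{prob}\label{mainprob}
Suppose that $\chi(G)=\chi(H)=\aleph_1$. Must $G$ and $H$ have a common subgraph
\begin{enumerate}[(a)]
\item of chromatic number $4$, or even
\item of chromatic number $\aleph_0$?
\end{enumerate}
\end{prob}

Our aim is to settle part (b).

\begin{theorem}\label{main}
For every infinite cardinal $\kappa$ there are triangle-free graphs $G$ and $H$ of size at most $2^\kappa$ such that
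\begin{enumerate}
\item $\chi(G)=\chi(H)=\kappa^+$, and
\item $\chi(X)\leq 42$ whenever $X$ embeds into both $G$ and $H$.
\end{enumerate}
\end{theorem}

Thus (b) fails in ZFC, it fails for graphs of size $\aleph_1$ under CH, and it cannot be repaired by increasing the chromatic number. We do not decide part (a).

Let us compare this with earlier work. The authors of \cite{EHS} suggested that every uncountably chromatic graph might contain all finite subgraphs of the shift graph $\Sh_n(\omega)$ for some $n$. These classes of finite graphs decrease with $n$, so this would have given a positive answer to (b). The suggestion was refuted by Hajnal and P. Komj\'ath \cite{half}. Later, Komj\'ath and Shelah \cite{KS} showed consistently, and C. Lambie-Hanson \cite{LH} in ZFC, that the chromatic numbers of the finite subgraphs of an uncountably chromatic graph can grow arbitrarily slowly. Such examples force highly chromatic common subgraphs to be large, but do not exclude them. As far as we know, even the consistency of a negative answer to (b) was open.

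Two natural approaches are ruled out by known results. First, homomorphisms cannot separate $G$ from $H$: the product $G\times H$ maps to both graphs and has infinite chromatic number \cite{hajnal}. Second, odd girth cannot separate them: by a recent theorem of R. Steiner \cite{steiner}, a graph of infinite chromatic number has subgraphs of infinite chromatic number and arbitrarily large odd girth. The corresponding statement for girth was recently disproved by Kohlmeyer and Kruer (see \cite{NW}), but our two graphs necessarily contain all even cycles.

\medskip

Our starting point is the amalgamation of \emph{twins}, as used by D. T. Soukup \cite{orient} in his work on the dichromatic number (see also \cite{KS} for an earlier use). There, a graph is forced by gluing copies of finite pieces along a common root. Colourings are defeated by adding edges between the copies, while the cycles created by the gluing are kept under control. We replace the forcing with a tree of sequences in which all continuations of a given root are present at once. Our twins are the vertices that continue the same root, and we no longer ask them to be isomorphic.

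The new ingredient is to \emph{count} twins. Every cycle contains a pair of twins, and twins make the tree branch. Consequently, in a finite subgraph with enough twins, the vertices that come later in the construction outnumber those that come earlier. Embeddings preserve cardinality, so a common subgraph of two such graphs must be built in essentially the same order in both. It remains to find two incompatible rules for this order, each of which allows uncountable chromatic number.

We borrow from several other constructions. Trees of sequences were used to obtain uncountably chromatic graphs in ZFC in \cite{half, trees, LH}. Our graphs are transfinite relatives of the graphs of A. Zykov \cite{zykov} and J. Burling \cite{burling}, and of the on-line game graphs of T. Krawczyk and B. Walczak \cite{KW}, who also use the branching of the underlying tree to bound chromatic numbers. The disjoint intervals in our labels come from the graphs without special cycles of \cite{half}, and the interlacing intervals from the Specker graphs of \cite{ER, EH0}.

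\medskip

In Section \ref{prelimsec} we fix the notation and introduce the two rules. In Section \ref{twinsec} we define the graphs and prove two lemmas on twins. Section \ref{chromsec} determines the chromatic number of the graphs, and Section \ref{commonsec} bounds the chromatic number of their common subgraphs. Some open problems are collected in Section \ref{probsec}.

\section{Preliminaries}\label{prelimsec}

Graphs are simple and undirected. We write $X\hookrightarrow G$ if $X$ is isomorphic to a subgraph of $G$, which need not be induced. The subgraph induced on a set $W$ is denoted by $G[W]$. A nonempty finite graph whose edges are covered by $r\geq 1$ forests has a vertex of degree less than $2r$, so by induction it is $2r$-colourable. We also need the de Bruijn--Erd\H os theorem.

\begin{fact}[\cite{dBE}]\label{compact}
If $k<\omega$ and all finite subgraphs of $X$ are $k$-colourable, then so is $X$.
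\end{fact}

\subsection{Set theoretic preliminaries}
Our notation follows \cite{kunen}. The length of a transfinite sequence $s$ is $\lh(s)$, and $s\cat x$ is $s$ extended by the single entry $x$. Throughout, $\kappa$ is an infinite cardinal. An \emph{interval} is a set of ordinals $[\alpha,\beta]$ with $\alpha\leq\beta<\kappa^+$, and $I<J$ means $\max I<\min J$. Besides the regularity of $\kappa^+$, we only use the following.

\begin{fact}[Fodor's lemma]\label{fodor}
If $\delta_0<\kappa^+$ and $h(\delta)<\delta$ for all $\delta_0<\delta<\kappa^+$, then $h$ is constant on a set of size $\kappa^+$.
\end{fact}

\subsection{Labels}
A \emph{label} is a triple $a=\bigl((S_i(a))_{i<\kappa},I(a),\sigma(a)\bigr)$ where
\begin{itemize}
\item $I(a)$ and all $S_i(a)$ are intervals, with $S_i(a)<I(a)$;
\item $\sigma(a)$ is a set of at most $\kappa$ labels, and the intervals $I(x)$ for $x\in\sigma(a)$ are pairwise disjoint subsets of $I(a)\setm\{\max I(a)\}$.
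\end{itemize}
This is a definition by recursion on the ordinal $t(a)=\max I(a)$. We call $a$ \emph{spread} if $S_i(a)<S_j(a)$ for all $i<j<\kappa$, and \emph{flat} if $S_i(a)=S_0(a)$ for all $i<\kappa$.

Suppose that $a$ and $b$ are both spread or both flat, and $i<\kappa$. We write $a\to_i b$ if
\begin{enumerate}[(L1)]
\item $a\in\sigma(b)$, and $t(x)\in S_i(a)$ for every $x\in\sigma(b)$ with $t(x)<t(a)$;
\item in the spread case, $S_j(b)\subseteq S_i(a)$ for all $j<\kappa$;\\
in the flat case, $S_0(b)<S_0(a)$.
\end{enumerate}
Note that $a\to_i b$ implies $I(a)\subseteq I(b)$ and $t(a)<t(b)$.

\section{Graphs built from twins}\label{twinsec}

In this section and the next, $L$ is either the set of all spread labels or the set of all flat labels.

We define \emph{words} and \emph{vertices} over $L$ by recursion on set theoretic rank, treating labels and words as objects of different sorts. A vertex is a word $v$ which has a last label; we denote this label by $\lab(v)$. A word is a sequence $s$ of length $<\kappa^+$, each entry of which is a label from $L$ or a vertex, such that the following conditions hold.
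\begin{enumerate}[(W1)]
\item The function $t$ is strictly increasing along the labels of $s$.
\item If $s(\xi)=z$ is a vertex, then $s\uhr\xi$ has a last label, $s\uhr \xi$ is a proper initial segment of $z$, and $z(\xi)$ is a label.
\item For a label $a$ of $s$, let the \emph{frame} of $a$ in $s$ consist of the entries after $a$ and before the next label (or up to the end of $s$, if $a$ is the last label). Then there is an injection $z\mapsto i(z)$ from this frame to $\kappa$ such that $a\to_{i(z)}\lab(z)$.
\end{enumerate}
The entries of $s$ are the values $s(\xi)$ only; entries of entries do not count. Initial segments of words are words.

The \emph{stem} of a vertex $v$, denoted by $\stem(v)$, is the initial segment of $v$ that ends with $\lab(v)$. The remaining entries of $v$ are its \emph{children}, and $v$ is a \emph{parent} of each of them. Let $\Gamma(L)$ be the graph which joins every vertex to its children. We put
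\[
G_\kappa=\Gamma(\text{spread labels})\quad\text{and}\quad H_\kappa=\Gamma(\text{flat labels}).
\]
Labels and words are hereditarily of size at most $\kappa$, so these graphs have at most $2^\kappa$ vertices.

Two distinct vertices are \emph{twins} if they have the same stem. A set of vertices is \emph{twin-free} if it contains no pair of twins, and \emph{twin-closed} if each of its elements has a twin in the set.

The next observation is immediate from (W2).

\begin{obs}\label{stemobs}
If $s$ is a word and $z=s(\xi)$ is a vertex, then $s\uhr\xi$ is a proper initial segment of $\stem(z)$. In particular,
\begin{enumerate}
\item every entry of $s$ before $z$ is an entry of $\stem(z)$, and so $z$ occurs only once in $s$;
\item if $z$ is a child of $y$, then $\stem(y)$ is a proper initial segment of $\stem(z)$.
\end{enumerate}
\end{obs}

For words $u$ and $s$, write $u\preceq s$ if $u$ is reached from $s$ in finitely many (possibly zero) steps, each passing to a proper initial segment or to an entry which is a vertex. Every step decreases the pair (rank, length) lexicographically. Hence $\preceq$ is a well-founded partial order, in which children precede their parents. Considering a minimal and a maximal vertex of a cycle, we get:

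\begin{obs}\label{forestobs}
A set of edges of $\Gamma(L)$ is a forest if no vertex is the child in two of them. The same holds if no vertex is the parent in two of them.
\end{obs}

Our first lemma says that cycles only arise through twins.

\begin{lemma}\label{cyclelemma}
Every cycle of $\Gamma(L)$ has a vertex whose two neighbours on the cycle are twins. Hence $\Gamma(L)$ is triangle-free, and twin-free sets induce forests.
\end{lemma}

\begin{proof}
We begin with two properties of $\preceq$:
\begin{enumerate}[(i)]
\item if the last entry of a word $s$ is a vertex $z$, then $u\prec s$ implies $u\preceq z$;
\item the set $\{u:u\preceq s\}$ is linearly ordered for every word $s$.
\end{enumerate}
Suppose that $s=s'\cat x$. A word reached from $s$ in one step is either $\preceq s'$ or equal to $x$. If $x$ is a vertex then $s'\preceq x$ by (W2), which proves (i). If $x$ is a label then $u\prec s$ implies $u\preceq s'$. If $s$ has limit length, then any two words $\prec s$ lie below a single proper initial segment of $s$. Now (ii) follows by induction on $\prec$.

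Let $z$ be a minimal vertex of a cycle $C$. Its neighbours $y,y'$ on $C$ are parents of $z$. Let $e$ and $e'$ be the initial segments of $y$ and $y'$ that end with the entry $z$.

We walk from $y$ to $y'$ along $C-z$ and show that $e\preceq v$ for each vertex $v$ on the way. This holds for $y$, and it is preserved when we move to a parent. Suppose that $e\preceq v$ and we move to a child $v'$ of $v$. By (ii), $e$ and $v'$ are comparable. If $v'\prec e$ then $v'\preceq z$ by (i), which contradicts the minimality of $z$ as $v'\neq z$. So $e\preceq v'$.

Thus $e,e'\preceq y'$, and so $e$ and $e'$ are comparable. If $e\prec e'$ then $e\preceq z\prec e$ by (i), which is impossible; $e'\prec e$ is excluded in the same way. Hence $e=e'$. This word contains the last label of both $y$ and $y'$, so $y$ and $y'$ are twins.

Finally, twins are not adjacent by Observation \ref{stemobs} (2), so $C$ is not a triangle.
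\end{proof}

The second lemma is the counting argument on which the paper rests.

\begin{lemma}\label{countlemma}
Suppose that $W$ and $U$ are finite sets of vertices such that
\begin{enumerate}
\item $W$ is nonempty and twin-closed, and
\item every $w\in W$ is an entry of at least two members of $U$.
\end{enumerate}
Then $|W|<|U|$.
\end{lemma}

\begin{proof}
For each $w\in W$, choose two members of $U$ with entry $w$, and let $e_w$ and $e'_w$ be their initial segments ending with $w$. Let $\mc E=\{e_w,e'_w:w\in W\}$, and let $n$ be the number of $w$ with $e_w\neq e'_w$. Then $|\mc E|=|W|+n$. Let $m$ be the number of elements of $\mc E$ that are maximal under end-extension.

\begin{tclaim}\label{leafclaim}
$m>|W|/2+n$.
\end{tclaim}

\begin{proof}
Group the elements of $\mc E$ according to the stem of their last entry. In each group choose one element of maximal length, and call it \emph{principal}. Let $\mc N$ be the set of the other elements of $\mc E$. There are at most $|W|/2$ groups by (1), so $|\mc N|\geq |W|/2+n$.

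Let $T$ be the tree of all initial segments of members of $\mc E$. For a non-maximal $s\in T$, let $d(s)\geq1$ be the number of words $s\cat x$ in $T$. Then
\begin{equation}\label{leaves}
\sum_s (d(s)-1)=m-1.
\end{equation}
Indeed, add the maximal words one at a time. Each one after the first leaves the previous tree at a single non-maximal node, and so increases the sum by one.

Take $s\cat z\in\mc N$ and let $s'\cat z'$ be the principal element of its group. By (W2), both $s$ and $s'$ are initial segments of $\stem(z)=\stem(z')$, and $s$ is followed there by a label. If $s=s'$, then the principal word $s\cat z'$ is an immediate successor of $s$ in $T$. Otherwise $s'$ is longer than $s$, and $s$ has an immediate successor in $T$ which ends with a label. In both cases $s$ has an immediate successor outside $\mc N$.

So for every non-maximal $s\in T$, at most $d(s)-1$ immediate successors of $s$ lie in $\mc N$. Now (\ref{leaves}) gives $|\mc N|\leq m-1$.
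\end{proof}

Each maximal element of $\mc E$ is an initial segment of a member of $U$, and no word extends two of them. All but at most $2n$ of them have the form $e_w=e'_w$, and these are initial segments of two members of $U$. Hence, by Claim \ref{leafclaim},
\[
|U|\geq m+(m-2n)>|W|.\qedhere
\]
\end{proof}

\section{Two graphs with large chromatic number}\label{chromsec}

Our next goal is the following.

\begin{theorem}\label{chromthm}
$\chi(G_\kappa)=\chi(H_\kappa)=\kappa^+$.
\end{theorem}

We first isolate the property of labels that is needed. Given $A\subseteq L$ and $d:A\to\kappa$, call $b\in L$ \emph{suitable} for $(A,d)$ if the following holds for all $i<\kappa$: if there is $a\in A$ with $d(a)=i$ and $S_i(a)=S_i(b)$, then there is $a'\in A$ with $d(a')=i$ and $a'\to_i b$.

\begin{lemma}\label{suitable}
Let $A\subseteq L$ and $d:A\to\kappa$. For every sufficiently large $\delta<\kappa^+$ there is a label $b\in L$ with $t(b)=\delta$ which is suitable for $(A,d)$.
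\end{lemma}

\begin{proof}
Call $\gamma<\kappa^+$ \emph{$i$-good} if for unboundedly many $\eta<\kappa^+$ there is $a\in A$ with $d(a)=i$ and $S_i(a)=[\gamma,\eta]$. We first choose a set $K\subseteq\kappa$, an $i$-good ordinal $\gamma_i$ for each $i\in K$, and intervals $(S_i)_{i<\kappa}$ so that
\begin{equation}\label{avoid}
\text{if } i\notin K \text{ then no } a\in A \text{ has } d(a)=i \text{ and } S_i(a)=S_i.
\end{equation}

\textbf{Case 1:} $L$ consists of the spread labels. Let $K$ be the set of $i$ for which an $i$-good ordinal exists, and let $\gamma_i$ be one. Choose $S_i$ by recursion on $i<\kappa$, with its left endpoint above all $\gamma_j$ for $j\in K$ and above all earlier intervals. If $i\notin K$ then this endpoint is not $i$-good, so a large enough right endpoint ensures (\ref{avoid}).

\textbf{Case 2:} $L$ consists of the flat labels. Let $K$ be the set of $i$ for which there are unboundedly many $i$-good ordinals. Pick $\gamma$ which is not $i$-good for any $i\notin K$. If $\eta$ is large enough, then (\ref{avoid}) holds with $S_i=[\gamma,\eta]$ for all $i$. For $i\in K$, pick an $i$-good $\gamma_i>\eta$.

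\smallskip

In both cases, let $\ell<\kappa^+$ lie above all $S_i$ and all $\gamma_i$. By recursion on $i\in K$, choose $a_i\in A$ with $d(a_i)=i$ and $S_i(a_i)=[\gamma_i,\eta_i]$, where $\eta_i>\ell$ and $\eta_i>t(a_j)$ for all $j\in K\cap i$. As $I(a_i)$ lies above $\eta_i$, the intervals $I(a_i)$ are pairwise disjoint, increasing and above $\ell$. So
\[
b=\bigl((S_i)_{i<\kappa},[\ell,\delta],\{a_i:i\in K\}\bigr)
\]
is in $L$ whenever $\delta$ exceeds $\ell$ and all $t(a_i)$.

We check that $a_i\to_i b$ for $i\in K$. Condition (L1) holds since $\gamma_i<\ell<t(a_j)<\eta_i$ for $j\in K\cap i$. Condition (L2) holds in Case 1 since $S_j\subseteq[\gamma_i,\ell]$ for all $j$, and in Case 2 since $\eta<\gamma_i$. Together with (\ref{avoid}), this shows that $b$ is suitable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chromthm}]
Every vertex has at most $\kappa$ children, so we can colour $\Gamma(L)$ with $\kappa^+$ colours by recursion on $\prec$.

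Suppose that $c$ is a proper colouring of $\Gamma(L)$ with colours from $\kappa$. By recursion on $\delta<\kappa^+$, we choose at some stages $\delta$ a label $b_\delta$ with $t(b_\delta)=\delta$ and a vertex $v_\delta$ with $\lab(v_\delta)=b_\delta$. The words $v_\delta$ will end-extend each other. We put $d(b_\delta)=c(v_\delta)$, and we let $A_\delta$ be the set of labels chosen before stage $\delta$.

If no $b\in L$ with $t(b)=\delta$ is suitable for $(A_\delta,d\uhr A_\delta)$, then we skip stage $\delta$. Otherwise, let $b_\delta$ be such a label. Start with the vertex $s$ obtained by appending $b_\delta$ to the union of the earlier $v_\varepsilon$. Replace $s$ by $s\cat z$ as long as there is a vertex $z$ such that
\begin{enumerate}[(i)]
\item $s$ is a proper initial segment of $z$ and $z(\lh(s))$ is a label,
\item $b_\delta\to_{c(z)}\lab(z)$, and
\item no child of $s$ has colour $c(z)$.
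\end{enumerate}
Take unions at limit steps. The children added have distinct colours. So $c$ witnesses (W3) for the last frame, and the process stops after fewer than $\kappa^+$ steps. Let $v_\delta$ be the resulting vertex.

\begin{tclaim}\label{keyclaim}
Let $i_\delta=c(v_\delta)$. The pairs $(i_\delta,S_{i_\delta}(b_\delta))$ are pairwise distinct.
\end{tclaim}

\begin{proof}
Suppose that the pair of stage $\delta$ has appeared earlier, and let $i=i_\delta$. As $b_\delta$ is suitable, there is $\varepsilon<\delta$ with $c(v_\varepsilon)=i$ and $b_\varepsilon\to_i b_\delta$. The word $v_\varepsilon$ is an initial segment of $v_\delta$, and it is followed there by a label. No child of $v_\varepsilon$ has colour $i$, because $c$ is proper. So at stage $\varepsilon$ we could have passed from $v_\varepsilon$ to its twin $v_\varepsilon\cat v_\delta$, a contradiction.
\end{proof}

Let $A$ be the set of all chosen labels. If $b$ is suitable for $(A,d)$ and $t(b)=\delta$, then $b$ is also suitable for $(A_\delta,d\uhr A_\delta)$, since $a'\to_i b$ implies $t(a')<\delta$. So by Lemma \ref{suitable}, no stage is skipped from some point on.

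Now $\max S_{i_\delta}(b_\delta)<\delta$, so by Fact \ref{fodor} this maximum takes a single value at $\kappa^+$ many stages. There are only $\kappa$ pairs $(i,S)$ with a given value of $\max S$. This contradicts Claim \ref{keyclaim}.
\end{proof}

\section{On the lack of common subgraphs with large chromatic number}\label{commonsec}

We now prove the remaining part of Theorem \ref{main}.

\begin{theorem}\label{commonthm}
If $X\hookrightarrow G_\kappa$ and $X\hookrightarrow H_\kappa$, then $\chi(X)\leq42$.
\end{theorem}

By Fact \ref{compact}, we may assume that $X$ is finite. Fix embeddings $v\mapsto v^G$ and $v\mapsto v^H$ of $X$ into $G=G_\kappa$ and $H=H_\kappa$. We apply the terminology of Section \ref{twinsec} to $X$ through these maps. For example, $u$ and $v$ are twins in $G$ if $u^G$ and $v^G$ are twins.

There are two ways in which the embeddings may disagree about the order of the construction. An ordered pair $(w,u)$ of vertices of $X$ is
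\begin{itemize}
\item an \emph{inversion} if $w^G$ is an entry of $\stem(u^G)$ and $u^H$ is an entry of $\stem(w^H)$;
\item a \emph{reversed edge} if $wu\in E(X)$, $w$ is a child of $u$ in $G$, and $u$ is a child of $w$ in $H$.
\end{itemize}
The two vertices of an inversion need not be adjacent. Lemma \ref{countlemma} lets us dispose of both kinds of pairs.

\begin{lemma}\label{peel}
There is a set $D\subseteq V(X)$ such that
\begin{enumerate}
\item $\chi(X[D])\leq 8$,
\item every inversion has a vertex in $D$, and
\item the reversed edges with no vertex in $D$ are covered by two forests.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the set $\mc F$ of all inversions and reversed edges. We delete pairs from $\mc F$ until it is empty. Along the way we build four sets of vertices $D^G_1,D^H_1,D^G_2,D^H_2$ and two sets of edges $R_1,R_2$, all initially empty. At a given step, let $W_1$ and $W_2$ be the sets of first and second coordinates of the pairs still in $\mc F$. Note that these sets only shrink.

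\textbf{Case 1:} for some $k\in\{1,2\}$ and $J\in\{G,H\}$, there is $v\in W_k$ which has no twin in $J$ belonging to $W_k$. Add $v$ to $D^J_k$, and delete all pairs with $k$th coordinate $v$.

\textbf{Case 2:} $W_1$ and $W_2$ are twin-closed in both $G$ and $H$. We cannot have both $|W_1|<|W_2|$ and $|W_2|<|W_1|$. So by Lemma \ref{countlemma}, one of the following holds:
\begin{enumerate}[(a)]
\item in $G$, some $w\in W_1$ is an entry of at most one member of $W_2$;
\item in $H$, some $u\in W_2$ is an entry of at most one member of $W_1$.
\end{enumerate}
Suppose (a). If $(w,u)\in\mc F$ then $w^G$ is an entry of $u^G$, so there is exactly one such pair. It is not an inversion: otherwise $w^G$ would be an entry of $\stem(u^G)$, and hence also of a twin of $u$ in $W_2$. So it is a reversed edge. We add it to $R_1$ and delete it from $\mc F$.

If (a) fails then (b) holds. By the same argument, $u$ is the second coordinate of exactly one pair in $\mc F$, and this pair is a reversed edge and not an inversion. We add it to $R_2$ and delete it from $\mc F$.

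\smallskip

Consider the sets at the end of the process. When a vertex $v$ entered $D^J_k$, all the later members of $D^J_k$ were still in $W_k$, so none of them is a twin of $v$ in $J$. Thus $D^J_k$ is twin-free in $J$, and it induces a forest by Lemma \ref{cyclelemma}. Let $D$ be the union of the four sets. Then (1) holds, and (2) holds since inversions are only deleted in Case 1.

A reversed edge which avoids $D$ is in $R_1\cup R_2$. The pairs in $R_1$ have distinct first coordinates, and those in $R_2$ have distinct second coordinates. So both sets are forests by Observation \ref{forestobs}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{commonthm}]
Let $D$ be given by Lemma \ref{peel} and let $Y=X-D$. As $Y$ has no inversions, Observation \ref{stemobs} (1) gives the following.
\begin{quote}
$(\ast)$\quad There are no $w,u\in V(Y)$ such that $w^G$ comes before $u^G$ among the entries of some word, and $u^H$ comes before $w^H$ among the entries of some word.
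\end{quote}

Call $(y,z)$ an \emph{arc} of $Y$ if $yz\in E(Y)$ and $z$ is a child of $y$ in both $G$ and $H$. Every edge of $Y$ is an arc or a reversed edge. If there is an arc leaving $y$, let $f(y)$ be the out-neighbour of $y$ which comes first in $y^G$. By $(\ast)$, it also comes first in $y^H$. The arcs $(y,f(y))$ form a forest by Observation \ref{forestobs}. We call all the other arcs \emph{main arcs}. Thus the edges of $Y$ that are not main arcs are covered by three forests.

We study the main arcs in a quotient of $Y$. For $v\in V(Y)$, let
\[
P(v)=(\stem(v^G),\stem(v^H)).
\]
We call these pairs \emph{nodes}. Let $\Lambda$ be the digraph on the nodes with an arc $(P(y),P(z))$ for every main arc $(y,z)$. A \emph{source} is a node with no in-neighbour in $\Lambda$.

For a node $p=(p^G,p^H)$ and $J\in\{G,H\}$, we write $t^J(p)$, $I^J(p)$ and $S^J_i(p)$ for the corresponding data of the label $\lab(p^J)$. If $(p,q)$ is an arc of $\Lambda$, then $p^J$ is an initial segment of $q^J$, and $\lab(p^J)\to_i\lab(q^J)$ for some $i$. In particular,
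\begin{equation}\label{nest}
\lab(p^J)\in\sigma(\lab(q^J)),\qquad I^J(p)\subseteq I^J(q),\qquad t^J(p)<t^J(q).
\end{equation}
We write $x\ll p$ if $I^G(x)<I^G(p)$ and $I^H(x)<I^H(p)$.

Say that a node $x$ is \emph{visible} at a node $q$ if there is a single $w\in V(Y)$ such that, for both $J=G$ and $J=H$, the label $\lab(x^J)$ occurs in $q^J$ and its frame there contains $w^J$.

\begin{tclaim}\label{visible}
Let $p,q,x,x'$ be nodes.
\begin{enumerate}
\item If $x$ and $x'$ are visible at $q$, then we cannot have both $t^G(x)<t^G(x')$ and $t^H(x')<t^H(x)$.
\item If $(p,q)$ is an arc, then $p$ is visible at $q$, and so is every node visible at $p$.
\item If $(p,q)$ is an arc, $x$ is visible at $q$ and $x\ll p$, then $x$ is visible at $p$.
\end{enumerate}
\end{tclaim}

\begin{proof}
(1) Suppose that both inequalities hold, and let $w$ and $w'$ witness the visibility of $x$ and $x'$. By (W1), $w^G$ comes before $w'^G$ in $q^G$, while $w'^H$ comes before $w^H$ in $q^H$. This contradicts $(\ast)$.

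(2) Let $(y,z)$ be a main arc with $P(y)=p$ and $P(z)=q$. In the last frame of $y^J$, the entry $f(y)^J$ comes before $z^J$. By Observation \ref{stemobs}, the part of $y^J$ before $z^J$ is an initial segment of $q^J$. So $f(y)$ witnesses that $p$ is visible at $q$. The second assertion holds since $p^J$ is an initial segment of $q^J$.

(3) We have $t^J(x)<t^J(p)$. So $\lab(x^J)$ and its whole frame come before $\lab(p^J)$ in $q^J$, and hence they lie in $p^J$.
\end{proof}

\begin{tclaim}\label{comparable}
If $p\neq p'$ are in-neighbours of a node $q$ and neither is a source, then $p\ll p'$ or $p'\ll p$.
\end{tclaim}

\begin{proof}
The argument is symmetric in $G$ and $H$, so assume that $p^G\neq p'^G$. Both words are initial segments of $q^G$ ending with a label, so their last labels differ by (W1). These labels are in $\sigma(\lab(q^G))$, so their intervals are disjoint. We may assume that $I^G(p)<I^G(p')$.

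Let $x$ be an in-neighbour of $p'$. Then $I^G(x)\subseteq I^G(p')$, so $t^G(p)<t^G(x)$. By Claim \ref{visible} (2), both $p$ and $x$ are visible at $q$. Now Claim \ref{visible} (1) and (\ref{nest}) give
\[
t^H(p)\leq t^H(x)<t^H(p').
\]
So $\lab(p^H)$ and $\lab(p'^H)$ are distinct members of $\sigma(\lab(q^H))$. Their intervals are disjoint, and hence $I^H(p)<I^H(p')$.
\end{proof}

Call an arc $(p,q)$ of $\Lambda$ \emph{late} if $q$ has an in-neighbour $x\ll p$. Call a node \emph{active} if a late arc leaves it. The next claim is the only place where the difference between spread and flat labels is used.

\begin{tclaim}\label{conflict}
For each $y\in V(Y)$, there is at most one main arc $(y,z)$ such that $(P(y),P(z))$ is late and $P(z)$ is active.
\end{tclaim}

\begin{proof}
Suppose that $(y,z_1)$ and $(y,z_2)$ are two such arcs. Let $p=P(y)$ and $q_k=P(z_k)$ for $k=1,2$. By (W3) for $y^G$, there are $i_1\neq i_2$ with $\lab(p^G)\to_{i_k}\lab(q_k^G)$. We may assume that $i_1<i_2$.

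As $(p,q_1)$ is late, $q_1$ has an in-neighbour $x\ll p$. As $q_2$ is active, there is an arc $(q_2,r)$ such that $r$ has an in-neighbour $x'\ll q_2$. By (\ref{nest}), we also have $x'\ll p$.

We apply Claim \ref{visible} (2) and (3). The node $x$ is visible at $q_1$, and hence at $p$. The node $x'$ is visible at $r$, hence at $q_2$, and hence at $p$.

In $G$, conditions (L1) and (L2) give, for some $j<\kappa$,
\[
t^G(x)\in S^G_{i_1}(p)\qquad\text{and}\qquad t^G(x')\in S^G_j(q_2)\subseteq S^G_{i_2}(p).
\]
The labels of $G$ are spread, so $t^G(x)<t^G(x')$. In $H$, where the labels are flat, the same conditions give
\[
t^H(x)\in S^H_0(p),\qquad t^H(x')\in S^H_0(q_2)\qquad\text{and}\qquad S^H_0(q_2)<S^H_0(p).
\]
So $t^H(x')<t^H(x)$. This contradicts Claim \ref{visible} (1).
\end{proof}

We can now colour $Y$. Consider the arcs of $\Lambda$ which are not late and join two non-sources. By Claim \ref{comparable}, at most one of them enters any given node. As $t^G$ increases along arcs, they form a forest. Fix a proper $2$-colouring of this forest, defined on all non-sources.

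Partition the nodes into five classes: the sources, the inactive non-sources of each colour, and the active non-sources of each colour. Pull this partition back to $V(Y)$ by $P$, and suppose that a main arc $(y,z)$ lies inside one class. Then $P(z)$ is not a source, and so neither is $P(y)$. The two nodes have the same colour, so $(P(y),P(z))$ is late. Hence $P(y)$ is active, and so is $P(z)$.

It follows that three of the classes contain no main arcs. Each of them induces a union of three forests, and so is $6$-colourable. In each of the other two classes, the main arcs form a forest by Claim \ref{conflict} and Observation \ref{forestobs}. These classes induce unions of four forests, and so are $8$-colourable. Altogether,
\[
\chi(X)\leq\chi(X[D])+\chi(Y)\leq 8+3\cdot6+2\cdot 8=42.\qedhere
\]
\end{proof}

Theorem \ref{main} follows from Lemma \ref{cyclelemma} and Theorems \ref{chromthm} and \ref{commonthm}. We also see that no other decreasing sequence of classes can replace the shift graphs in the suggestion of \cite{EHS}, even for graphs of very large chromatic number.

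\begin{cor}
Let $\mc K_0\supseteq\mc K_1\supseteq\dots$ be classes of finite graphs, each of unbounded chromatic number. For every infinite $\kappa$ there is a graph of chromatic number $\kappa^+$ which omits a member of each $\mc K_n$.
\end{cor}

\begin{proof}
Otherwise, for some $n$, every member of $\mc K_n$ embeds into both $G_\kappa$ and $H_\kappa$. This contradicts Theorem \ref{commonthm}.
\end{proof}

\section{Open problems}\label{probsec}

By Theorem \ref{main}, there is a largest integer $k^*$ such that any two graphs of chromatic number $\aleph_1$ have a common subgraph of chromatic number $k^*$. Together with the theorem on long odd cycles \cite{EHS, thomassen}, we have $3\leq k^*\leq42$. We do not expect the upper bound to be sharp. Problem \ref{mainprob} (a) is the second half of the following.

\begin{prob}
Determine $k^*$. In particular, is $k^*\geq4$?
\end{prob}

Our bound on the size of $G_\omega$ and $H_\omega$ gives graphs of size $\aleph_1$ only under CH.

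\begin{quest}
Does ZFC prove that there are two graphs of size and chromatic number $\aleph_1$ with no common subgraph of infinite chromatic number?
\end{quest}

It is also natural to ask for more than two graphs.

\begin{quest}
Are there infinitely many, or even continuum many, uncountably chromatic graphs, no two of which have a common subgraph of infinite chromatic number?
\end{quest}

Finally, our proof needs Lemma \ref{countlemma} in both graphs. We do not know whether one of them can be taken to be a shift graph.

\begin{quest}
Suppose that $\chi(G)>\omega$ and $2\leq n<\omega$. Do $G$ and $\Sh_n(\omega)$ have common finite subgraphs of arbitrarily large chromatic number?
\end{quest}

\end{document}
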